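\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\asum}{\sideset{}{^{\ast}}\sum}
\newcommand{\1}{\mathbf{1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}

\title{The binary Goldbach problem for primes with restricted digits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in every sufficiently large base, almost all even numbers are sums of two primes that both avoid a prescribed digit. If the digit is not $1$ and the base is large in terms of $\varepsilon$, there are $O(X^{1/2+\varepsilon})$ exceptions up to $X$. We also obtain an asymptotic formula for the number of representations, and we treat primes that avoid a long word in an arbitrary base.

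The proof replaces the primes by Heath-Brown's model in a fourth moment sense, with a power saving that survives multiplication by the digit condition. This step uses the recently established zero-free half-plane for Dirichlet $L$-functions. The model problem is then solved for every target, one carry pattern at a time.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a base $g$ and a digit $a_0\in\{0,\dots,g-1\}$. The integers whose base $g$ expansion avoids $a_0$ form a thin set, with about $X^{\log(g-1)/\log g}$ elements up to $X$. Maynard~\cite{may1,may2} showed that this set contains infinitely many primes when $g\geq 10$. Leng and Sawhney~\cite{ls} showed that, for large $g$, every large odd number is a sum of three of these primes. Our main result is the corresponding binary statement for almost all even numbers.

\begin{theorem}\label{MT1}
Let $\varepsilon>0$, let $g$ be sufficiently large in terms of $\varepsilon$, and let $a_0\in\{0,\dots,g-1\}$. The number of even $N\leq X$ that are not the sum of two primes without the digit $a_0$ in base $g$ is $O(X^{1/2+\varepsilon})$ if $a_0\neq 1$, and $O(X^{1-1/256})$ if $a_0=1$.
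\end{theorem}

The digit $1$ is special for a concrete reason. If two primes without this digit add up to $2g^k-m$ with $m>0$, then both lie in $(g^k-m,g^k)$. The exponent $1/2+\varepsilon$ would therefore produce primes in prescribed intervals of length $O(X^{1/2+\varepsilon})$.

The method allows almost half of the digits to be removed. It also says something in small bases such as $2$ and $10$.

\begin{theorem}\label{MT2}
Let $\varepsilon>0$, and let $\mathcal P$ be one of the following sets.
\begin{enumerate}
\item The primes whose base $g$ digits are all at most $0.51g$, where $g$ is sufficiently large in terms of $\varepsilon$.
\item The primes whose base $b$ expansion does not contain a given word $w$, where $b\geq 2$ is arbitrary and the length of $w$ is sufficiently large in terms of $\varepsilon$.
\end{enumerate}
Then all but $O(X^{1/2+\varepsilon})$ even $N\leq X$ lie in $\mathcal P+\mathcal P$.
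\end{theorem}

In part (1), the constant $0.51$ cannot be replaced by one below $1/2$. No carries would then occur, and $\mathcal P+\mathcal P$ would have density zero. Both theorems follow from an asymptotic formula for a general class of digit conditions, Theorem~\ref{thm:asymp} below.

\subsection{Previous works}

Write $E(X)$ for the number of even $N\leq X$ that are not sums of two unrestricted primes. Among the known estimates are
\begin{align*}
E(X)&\ll X^{1-c} &&\text{(Montgomery and Vaughan~\cite{mv})},\\
E(X)&\ll X^{0.72} &&\text{(Pintz~\cite{pintz})},\\
E(X)&\ll X^{7/12+o(1)} &&\text{(Pintz and Alth\"ofer~\cite{pa})},\\
E(X)&\ll X^{1/2+o(1)} &&\text{(Li and Liu~\cite{ll})}.
\end{align*}
The last two rely on the quasi-Riemann hypothesis, proved in a recent preprint of OpenAI~\cite{qrh}. Our results rely on it too; see Theorem~\ref{thm:qrh}. Theorem~\ref{MT1} shows that the exponent of Li and Liu persists, up to $\varepsilon$, when both primes are confined to a polynomially thin digital set.

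The distribution of integers with missing digits in residue classes was studied by Erd\H{o}s, Mauduit and S\'ark\"ozy~\cite{ems} and by Dartyge and Mauduit~\cite{dm}. The work closest to ours is the ternary theorem of Leng and Sawhney~\cite{ls}. We are not aware of an earlier binary result for these primes, even with $o(X)$ exceptions.

For $a_0\neq1$, Theorem~\ref{MT1} gives back the existence statement of~\cite{ls}. It even allows the third summand to be drawn from any set of at least $N^{1/2+2\varepsilon}$ odd numbers below $N$. It also shows that almost all even numbers that themselves avoid $a_0$ are sums of two primes that avoid $a_0$.

\subsection{Background and strategy}

Let $\A$ be the set of integers obeying the digit condition. The number of solutions of $n+n'=N$ in $\A$ depends on every digit of $N$, and it can vary by a power of $N$. So we cannot expect a smooth main term, and we need errors that save a power of $N$.

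\subsubsection{Replacing the primes by a model}
We use Heath-Brown's model~\cite{hb},
\[
\Lambda_Q(n)=\sum_{q\leq Q}\frac{\mu(q)}{\varphi(q)}c_q(n),
\]
with $Q=X^{1/4}$. Li and Liu~\cite{ll} showed that the minor arcs contribute $O(X^{5/2+o(1)})$ to the fourth moment of the exponential sum over primes. We need the same bound for $\Lambda-\Lambda_Q$ over the whole circle. We prove this form in full, but the exponent $5/2$ and its use in Goldbach's problem are theirs.

\subsubsection{Inserting the digit condition}
A bound over the whole circle is invariant under translation. Multiplying by $\1_\A$ therefore costs only the $L^1$ norm of its Fourier transform, which is a small power of $X$ when $g$ is large. Power-saving Fourier approximation of $\Lambda$ by a model appears in Green~\cite{green} and in Grimmelt and Ter\"av\"ainen~\cite{gt}. The latter use it to absorb sieve weights of polynomial size in the same way.

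The cross term between $\Lambda-\Lambda_Q$ and the model needs more care, because the model has a large fourth moment. We cut the model at a slightly lower level $P$. The part below $P$ is estimated for each $N$ by the large sieve, and the rest is estimated on average.

\subsubsection{The model problem}
Once the carries in $n+n'=N$ are fixed, the digits of $n$ vary independently. Conditioning on carries is also used in~\cite{ls}. On each large product set obtained in this way, we evaluate the sum of $\Lambda_Q(n)\Lambda_Q(N-n)$ by large sieve estimates of the kind found in~\cite{dm,may1,may2}. The small product sets are negligible in total.

\section{Notation and structure}

\subsection{Notation}
We write $e(x)=e^{2\pi i x}$, and $\|x\|$ for the distance from $x$ to $\Z$. A starred sum runs over reduced residues, and $c_q(n)=\sum^*_{a(q)}e(an/q)$ is Ramanujan's sum. The letter $p$ denotes a prime, and $\omega(r)$ is the number of prime divisors of $r$.

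For finitely supported $f$ we put $\widehat f(\alpha)=\sum_n f(n)e(n\alpha)$, and for a finite set $D$ we abbreviate $\widehat{\1_D}$ to $\widehat D$. Norms of Fourier transforms are taken on $\R/\Z$, where $|\Omega|$ denotes Lebesgue measure. Additive convolution is denoted by $*$.

A factor $X^{o(1)}$ stands for $O_\xi(X^\xi)$, for every $\xi>0$. Implied constants may depend on $\varepsilon$ and on the base.

\subsection{Choices of parameters}
We may assume that $0<\varepsilon\leq 1/4$. We set
\[
\delta=\varepsilon/8,\qquad \eta=\varepsilon/100,\qquad Q=X^{1/4}.
\]
The base $g$ is large in terms of $\varepsilon$, and $X$ is large in terms of $g$.

\subsection{Digital sets}
\begin{definition}
A set $\A\subset\N$ is \emph{digital} if, for each $l\geq1$, its elements with exactly $l$ digits in base $g$ are the numbers
\[
\sum_{0\leq i<l}d_ig^i,\qquad d_i\in D_{l,i},
\]
where each $D_{l,i}\subset\{0,\dots,g-1\}$ is a union of at most $g^\eta$ intervals of integers and $0\notin D_{l,l-1}$.
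\end{definition}

For such a set, define
\begin{align*}
r_\A(N)&=\#\{(n,n')\in\A^2:\ n+n'=N,\ (nn',g)=1\},\\
\mathfrak S_g(N)&=\Bigl(\frac{g}{\varphi(g)}\Bigr)^2\prod_{p\nmid g}\Bigl(1+\frac{c_p(N)}{(p-1)^2}\Bigr).
\end{align*}
Note that $\mathfrak S_g(N)\gg1$ for even $N$.

\begin{theorem}[Asymptotic formula]\label{thm:asymp}
Let $\A$ be digital. For all but $O(X^{1/2+\varepsilon})$ integers $2\leq N\leq X$ we have
\[
\sum_{\substack{p+p'=N\\ p,p'\in\A}}\log p\log p'
=\Bigl(\mathfrak S_g(N)+O\bigl((\log N)^{-1/7}\bigr)\Bigr)r_\A(N)+O(N^{1-\delta}).
\]
\end{theorem}

\subsection{Zeros of $L$-functions}
Apart from textbook material, we use the following two results.

\begin{theorem}[OpenAI~\cite{qrh}]\label{thm:qrh}
No Dirichlet $L$-function has a zero with real part greater than $7/8$.
\end{theorem}

\begin{theorem}[Huxley~\cite{huxley}, Jutila~\cite{jutila}]\label{thm:density}
Let $N(s,U,\chi)$ count the zeros of $L(\cdot,\chi)$ with real part at least $s$ and imaginary part in $[-U,U]$. Put $A(s)=12/5$ for $1/2\leq s<4/5$ and $A(s)=2$ for $4/5\leq s\leq1$. Then for $q,R,U\geq1$ and $\xi>0$,
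\begin{align*}
\sum_{\chi\,(q)}N(s,U,\chi)&\ll_\xi(qU)^{A(s)(1-s)+\xi},\\
\sum_{q\leq R}\ \sum_{\chi\,(q)\ \mathrm{primitive}}N(s,U,\chi)&\ll_\xi(R^2U)^{A(s)(1-s)+\xi}.
\end{align*}
\end{theorem}

\subsection{Structure}
Section~\ref{sec:fourier} proves the fourth moment bound, Proposition~\ref{prop:L4}. Section~\ref{sec:replace} uses it to replace the primes by the model in a weighted Goldbach problem. Section~\ref{sec:digits}, which is independent of these, treats the model problem. Section~\ref{sec:final} proves Theorems~\ref{thm:asymp}, \ref{MT1} and~\ref{MT2}.

\section{A fourth moment approximation}\label{sec:fourier}

Put
\[
S(\alpha)=\sum_{n\leq X}\Lambda(n)e(n\alpha),\qquad
S_P(\alpha)=\sum_{n\leq X}\Lambda_P(n)e(n\alpha),\qquad
I(\beta)=\sum_{n\leq X}e(n\beta).
\]
Since $|c_q(n)|\leq(q,n)$, we have $\Lambda_P(n)\ll X^{o(1)}$ for $1\leq n,P\leq X$.

\begin{proposition}[Fourth moment]\label{prop:L4}
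For $1\leq P\leq X^{1/4}$ we have
\[
\|S-S_P\|_4^4\ll X^{3+o(1)}P^{-2}.
\]
\end{proposition}

\subsection{The contribution of the zeros}
For a character $\chi$, let $\rho$ run with multiplicity over the non-trivial zeros of the associated primitive $L$-function whose imaginary part $\gamma$ satisfies $|\gamma|\leq X$. Write
\[
\sigma_\rho=\max(1/2,\operatorname{Re}\rho),\qquad
J(\rho,\beta)=\int_2^Xu^{\rho-1}e(\beta u)\dd u.
\]
If $\chi$ has modulus $q\leq X$ and $2\leq y\leq X$, the explicit formula~\cite[Chapter 12]{mvbook} gives
\[
\sum_{n\leq y}\bigl(\Lambda(n)\chi(n)-\1_{\chi=\chi_0}\bigr)
=-\sum_\rho\int_2^yu^{\rho-1}\dd u+O(\log^2X).
\]
Let $(a,q)=1$. Expanding $e(an/q)$ in characters and summing by parts, we obtain
\begin{equation}\label{eq:explicit}
S(a/q+\beta)=\M-Z^+-Z^-+O\bigl(q^{1/2}(1+X|\beta|)\log^2X\bigr),
\end{equation}
where
\[
\M=\frac{\mu(q)}{\varphi(q)}I(\beta),\qquad
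Z^\pm=\frac1{\varphi(q)}\sum_{\chi\,(q)}\tau(\overline\chi)\chi(a)\sideset{}{^\pm}\sum_\rho J(\rho,\beta).
\]
Here $\tau$ is the Gauss sum. The sign $+$ selects the zeros with $\sigma_\rho>4/5$, and the sign $-$ selects the others.

\begin{lemma}[Mean squares and pointwise bounds]\label{lem:Z}
The following hold.
\begin{enumerate}
\item Let $T\geq1$ and $K=qT$. Then
\begin{align*}
\asum_{a(q)}\int_{|\beta|\leq T/X}|Z^+|^2\dd\beta&\ll X^{3/4+o(1)}K^{1/4}&&\text{if }K\ll X,\\
\asum_{a(q)}\int_{|\beta|\leq T/X}|Z^-|^2\dd\beta&\ll X^{3/5+o(1)}K^{12/25}&&\text{if }K\ll X^{5/6}.
\end{align*}
The same bounds hold for the sums of the left-hand sides over $q\leq R$, with $K=R^2T$.
\item Let $H=q\max(1,X|\beta|)$. Then $Z^+\ll X^{7/8+o(1)}H^{-1/4}$ if $H\leq X^{1/2}$, and $Z^-\ll X^{4/5+o(1)}$ if $H\leq X^{5/12}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Give each zero the weight $w_\rho=T/(T+|\gamma|)$. Each $L$-function has $O(\log X)$ zeros with $\gamma$ in any unit interval. So in Theorem~\ref{thm:density} we may replace $A(s)(1-s)$ by its minimum with $1$. Split $\gamma$ dyadically, and split $\sigma_\rho$ into intervals of length $1/\log X$. For $j\in\{1,2\}$ and either family of characters, this gives
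\begin{equation}\label{eq:zerosum}
\begin{aligned}
\sum_\chi\sideset{}{^+}\sum_\rho w_\rho X^{j\sigma_\rho}&\ll X^{o(1)}\max_{4/5\leq s\leq7/8}X^{js}K^{2(1-s)},\\
\sum_\chi\sideset{}{^-}\sum_\rho w_\rho X^{j\sigma_\rho}&\ll X^{o(1)}\max_{1/2\leq s\leq4/5}X^{js}K^{12(1-s)/5}.
\end{aligned}
\end{equation}
The upper limit $7/8$ comes from Theorem~\ref{thm:qrh}.

(1) We claim that, for any collection of zeros of a single $L$-function,
\begin{equation}\label{eq:onechar}
\int_{|\beta|\leq T/X}\Bigl|\sum_\rho J(\rho,\beta)\Bigr|^2\dd\beta
\ll X^{o(1)}\sum_\rho w_\rho X^{2\sigma_\rho-1}.
\end{equation}
For any coefficients $z_\rho$, expanding the square gives
\begin{equation}\label{eq:square}
\begin{aligned}
\int_2^X\Bigl|\sum_\rho z_\rho u^{\rho-1}\Bigr|^2\dd u
&\ll\log X\sum_{\rho,\rho'}\frac{|z_\rho z_{\rho'}|X^{\sigma_\rho+\sigma_{\rho'}-1}}{1+|\gamma-\gamma'|}\\
&\ll X^{o(1)}\sum_\rho|z_\rho|^2X^{2\sigma_\rho-1}.
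\end{aligned}
\end{equation}
With Plancherel's theorem, this handles the zeros with $|\gamma|\leq T$.

For the zeros with $U<|\gamma|\leq2U$, where $U\geq T$, put $Y(u)=\sum_\rho u^\rho/\rho$. Then
\[
\sum_\rho J(\rho,\beta)=Y(X)e(\beta X)-Y(2)e(2\beta)-2\pi i\beta\int_2^XY(u)e(\beta u)\dd u.
\]
By Cauchy--Schwarz, $|Y(X)|^2+|Y(2)|^2\ll X^{o(1)}U^{-1}\sum_\rho X^{2\sigma_\rho}$. The boundary terms therefore contribute $\ll X^{o(1)}(T/U)\sum_\rho X^{2\sigma_\rho-1}$ to the integral in~\eqref{eq:onechar}. By Plancherel and~\eqref{eq:square}, the last term contributes $\ll X^{o(1)}(T/U)^2\sum_\rho X^{2\sigma_\rho-1}$. Combining the $O(\log X)$ ranges proves~\eqref{eq:onechar}.

By orthogonality,
\[
\asum_{a(q)}|Z^\pm|^2=\frac1{\varphi(q)}\sum_{\chi\,(q)}|\tau(\overline\chi)|^2\Bigl|\sideset{}{^\pm}\sum_\rho J(\rho,\beta)\Bigr|^2.
\]
If $\chi$ has conductor $r$, then $|\tau(\overline\chi)|^2\leq r$. Also $\sum_{q\ll X,\ r\mid q}r/\varphi(q)\ll X^{o(1)}$. So in both versions of the statement, each primitive character has total weight $O(X^{o(1)})$. Now apply~\eqref{eq:onechar} and~\eqref{eq:zerosum} with $j=2$. In the stated ranges of $K$, the maxima are attained, up to a constant, at $s=7/8$ and $s=4/5$.

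(2) Put $T=\max(1,X|\beta|)$, and consider the part of $J(\rho,\beta)$ with $u$ in a subinterval of $[y,2y]$. If $|\gamma|\geq20T$, it is $O(y^{\sigma_\rho}/|\gamma|)$ by the first derivative test. In all cases it is
\[
\ll y^{\sigma_\rho}\min\bigl(1,(y|\beta|)^{-1/2}\bigr)\leq X^{\sigma_\rho}T^{-1/2}.
\]
This is trivial if $y|\beta|\leq1$. Otherwise it follows from the first derivative test when $|\gamma|\leq y|\beta|$, and from the second derivative test when $|\gamma|>y|\beta|$. Hence $J(\rho,\beta)\ll w_\rho X^{\sigma_\rho+o(1)}T^{-1/2}$, and
\[
Z^\pm\ll X^{o(1)}H^{-1/2}\sum_{\chi\,(q)}\sideset{}{^\pm}\sum_\rho w_\rho X^{\sigma_\rho}.
\]
Apply~\eqref{eq:zerosum} with $j=1$ and $K=H$. In the stated ranges, the two maxima are $X^{7/8}H^{1/4}$ and $X^{4/5}H^{12/25}$.
\end{proof}

\subsection{Large values}
Define the \emph{height} of $\alpha\in\R/\Z$ by
\[
H(\alpha)=\min_{q\geq1,\ (a,q)=1}\max(q,X|q\alpha-a|).
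\]
By Dirichlet's theorem, $H(\alpha)\leq X^{1/2}$. Let $a/q$ be a minimising fraction with least denominator $q=q(\alpha)$, and put $\beta=\alpha-a/q$. We write $\M(\alpha)$ and $Z^\pm(\alpha)$ for the terms of~\eqref{eq:explicit} at this fraction. Note that $\M(\alpha)\ll X^{1+o(1)}/H(\alpha)$.

The next lemma is an additive form of the Hal\'asz--Montgomery large values argument.

\begin{lemma}[Large values]\label{lem:large}
Fix $\xi>0$ and let $V\gg X^{3/4+\xi}$. Let $\Omega\subset\R/\Z$ be a measurable set on which
\[
H(\alpha)>X^{1/4},\qquad |S(\alpha)|\geq V,\qquad |Z^-(\alpha)|\geq V.
\]
Then $|\Omega|\ll X^{5/2+o(1)}V^{-4}$.
\end{lemma}

\begin{proof}
We may assume that $H<H(\alpha)\leq2H$ on $\Omega$, for some $H\geq X^{1/4}$.

\textbf{Reduction to a bilinear sum.}
We use Heath-Brown's identity of order $5$~\cite[Proposition 13.3]{ik}. It writes $\Lambda$ on $[1,X]$ as a combination of $X^{o(1)}$ Dirichlet convolutions, each with at most ten factors. Each factor is $\mu$, $1$ or $\log$ on a dyadic range, and the factors $\mu$ have size $O(X^{1/5})$.

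Suppose that some factor has size at least $X^{1/4}$. Choose a reduced fraction $a_1/q_1$ with $q_1\leq X^{3/4}$ and $|q_1\alpha-a_1|\leq X^{-3/4}$. Since $H(\alpha)>X^{1/4}$, we have $q_1>X^{1/4}$. By the type I estimate~\cite[Lemma 13.7]{ik}, this convolution contributes
\[
\ll X^{o(1)}\bigl(X/q_1+X^{3/4}+q_1\bigr)\ll X^{3/4+o(1)}
\]
to $S(\alpha)$. This is negligible compared with $V$.

Otherwise all factors have size below $X^{1/4}$. Collect them in decreasing order of size until their product reaches $X^{2/5}$ or none remain. The first two have product below $X^{1/2}$, and any further factor collected is below $X^{1/5}$. So both the collected factors and the remaining ones have product $O(X^{3/5})$.

Let $m$ run over the smaller of these two groups and $n$ over the other. Remove the condition $mn\leq X$ by~\cite[Lemma 13.11]{ik}. We obtain coefficients $a_m,b_n\ll X^{o(1)}$ such that
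\begin{equation}\label{eq:bilinear}
V|\Omega|\ll X^{o(1)}\int_\Omega\Bigl|\sum_{m\leq M}\sum_{n\leq L}a_mb_ne(mn\alpha)\Bigr|\dd\alpha.
\end{equation}
After enlarging $M$ and $L$ if necessary, we may assume that
\[
X^{2/5}\leq M\ll X^{1/2},\qquad X\leq ML\ll X.
\]

\textbf{Duality.}
Let
\[
\Phi(n)=\max(0,2-|n|/L),\qquad
\Psi(m)=\frac{\pi^2}{4}\Bigl(\frac{\sin(\pi m/2M)}{\pi m/2M}\Bigr)^2.
\]
These functions are non-negative, and are at least $1$ on $[0,L]$ and $[0,M]$ respectively. By Poisson summation, their Fourier series satisfy $\widehat\Phi\geq0$ and $\widehat\Psi(x)\ll M\1_{\|x\|\leq1/M}$.

Remove the absolute value in~\eqref{eq:bilinear} with a unimodular function of $\alpha$. Apply Cauchy--Schwarz in $n$, insert $\Phi(n)$, and expand the square. Since $\widehat\Phi\geq0$, we get
\begin{align*}
V^2|\Omega|^2&\ll X^{o(1)}L\int_\Omega\int_\Omega\sum_{m,m'}\Psi(m)\Psi(m')\widehat\Phi(m\alpha-m'\alpha')\dd\alpha\dd\alpha'\\
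&=X^{o(1)}L\sum_n\Phi(n)\Bigl|\int_\Omega\widehat\Psi(n\alpha)\dd\alpha\Bigr|^2\\
&\ll X^{o(1)}LM^2\Bigl(|\Omega|^2+\sum_{1\leq n\leq2L}|\Omega_n|^2\Bigr),
\end{align*}
where $\Omega_n=\{\alpha\in\Omega:\|n\alpha\|\leq1/M\}$. As $LM^2\ll X^{3/2}$, the term $|\Omega|^2$ can be absorbed into the left-hand side.

For fixed $\alpha\in\Omega$, consider the integer points $(n,b)$ with $|n|\leq2L$ and $|n\alpha-b|\leq1/M$. If they span $\R^2$, their number is at most a constant times the area of this region, so it is $O(L/M)$. Otherwise they are multiples of one primitive vector, and the definition of height shows that $O(L/H)$ of them are non-zero. Thus $\sum_n|\Omega_n|\ll|\Omega|L(M^{-1}+H^{-1})$, and
\begin{equation}\label{eq:halasz}
V^2|\Omega|\ll X^{2+o(1)}\bigl(X^{-2/5}+H^{-1}\bigr)\max_{1\leq n\leq2L}|\Omega_n|.
\end{equation}
Let $c>0$ be a small constant.

\textbf{The case $H>cX^{2/5}$.}
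Each $\alpha\in\Omega_n$ lies within $T/X$ of a reduced fraction $a'/q'$ with $q'\mid n$, where $T=\max(1,X/(nM))$. We have $q'T\ll X^{3/5}$. Apply~\eqref{eq:explicit} at $a'/q'$. By the minimality in the definition of $H(\alpha)$, the main term is $O(X^{1+o(1)}/H)$. The error term is $O(X^{3/5+o(1)})$. Hence $|Z^+|+|Z^-|\geq V/2$ at this fraction. Summing Lemma~\ref{lem:Z}(1) over $q'\mid n$ gives
\[
V^2|\Omega_n|\ll X^{o(1)}\bigl(X^{3/4+3/20}+X^{3/5+36/125}\bigr)\ll X^{9/10+o(1)}.
\]
Now~\eqref{eq:halasz} gives $V^4|\Omega|\ll X^{8/5+9/10+o(1)}=X^{5/2+o(1)}$.

\textbf{The case $H\leq cX^{2/5}$.}
Let $\alpha\in\Omega_n$, with $|n\alpha-b|\leq1/M$, and let $a/q$ be its minimising fraction. If $c$ is small enough, then
\[
|na-bq|\leq q|n\alpha-b|+n|q\alpha-a|\leq\frac{2H}{M}+\frac{4LH}{X}<1.
\]
So $q(\alpha)\mid n$. Apply the bound for $Z^-$ in Lemma~\ref{lem:Z}(1) to each $q\mid n$ with $q\leq 2H$, taking $T=2H/q$. This gives
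\[
V^2|\Omega_n|\ll X^{3/5+o(1)}H^{12/25}.
\]
Now~\eqref{eq:halasz} gives $V^4|\Omega|\ll X^{13/5+o(1)}H^{-13/25}$. This is $O(X^{5/2})$, because $H\geq X^{1/4}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:L4}}
We have
\[
S_P(\alpha)=\sum_{r\leq P}\frac{\mu(r)}{\varphi(r)}\asum_{b(r)}I(\alpha-b/r).
\]
Let $a/q$ be the minimising fraction of $\alpha$, so that $q\leq X^{1/2}$ and $|\beta|\leq1/(qX^{1/2})$. Every other fraction in the sum satisfies $\|\alpha-b/r\|\geq1/(2qr)$. For a given $r$, these fractions contribute $O(qr+r\log2r)$ to the inner sum. Hence $S_P(\alpha)=\1_{q\leq P}\M(\alpha)+O(X^{3/4})$. By~\eqref{eq:explicit},
\begin{equation}\label{eq:difference}
S-S_P=\1_{q>P}\M-Z^+-Z^-+O(X^{3/4}).
\end{equation}

Fix $\xi>0$. By Parseval's identity, the set where $|S-S_P|\leq X^{3/4+\xi}$ contributes $O(X^{5/2+3\xi})$ to the fourth moment. On the complement, the error in~\eqref{eq:difference} is negligible. For the first term,
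\[
\int_0^1\1_{q(\alpha)>P}|\M(\alpha)|^4\dd\alpha\ll X^3\sum_{q>P}\varphi(q)^{-3}\ll X^{3+o(1)}P^{-2}.
\]

Next split the circle dyadically into sets on which $q(\alpha)\asymp R$ and $\max(1,X|\beta|)\asymp T$. Put $H=RT$, so that $R^2T\leq H^2\ll X$. Bound two of the four factors pointwise and use the mean square for the other two. By Lemma~\ref{lem:Z}, on each such set
\[
\int|Z^+|^4\ll X^{o(1)}\cdot X^{7/4}H^{-1/2}\cdot X^{3/4}H^{1/2}=X^{5/2+o(1)}.
\]
In the same way,
\[
\int_{H(\alpha)\leq X^{1/4}}|Z^-|^4\ll X^{8/5+3/5+6/25+o(1)}\ll X^{5/2}.
\]

It remains to consider those $\alpha$ in the complement for which
\[
H(\alpha)>X^{1/4}\quad\text{and}\quad |Z^-|\geq4\bigl(|Z^+|+\1_{q>P}|\M|\bigr).
\]
For these, $X^{3/4+\xi}<|S-S_P|\ll|Z^-|$ and $\M\ll X^{3/4+o(1)}$. So~\eqref{eq:explicit} gives $|S|\geq|Z^-|/2$. Applying Lemma~\ref{lem:large} to each of the $O(\log X)$ ranges $2V\leq|Z^-|<4V$ bounds their contribution by $O(X^{5/2+o(1)})$. Since $\xi$ is arbitrary and $X^{5/2}\leq X^3P^{-2}$, the proposition follows. \qed

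\section{From primes to Heath-Brown's model}\label{sec:replace}

\begin{proposition}[Replacing the primes]\label{prop:replace}
Let $u$ be supported on $[1,X]$ with $\|\widehat u\|_1\ll X^{\delta/4}$. For all but $O(X^{1/2+\varepsilon})$ integers $N$ we have
\[
(u\Lambda)*(u\Lambda)(N)=(u\Lambda_Q)*(u\Lambda_Q)(N)+O(X^{1-\delta}).
\]
\end{proposition}

\begin{proof}
Put $P=X^{1/4-4\delta}$ and
\[
f=(\Lambda-\Lambda_Q)\1_{[1,X]},\qquad h=(\Lambda+\Lambda_Q-2\Lambda_P)\1_{[1,X]}.
\]
The difference of the two convolutions in the statement is
\[
2(uf)*(u\Lambda_P)+(uf)*(uh).
\]
By Proposition~\ref{prop:L4},
\[
\|\widehat f\|_4^4\ll X^{5/2+o(1)},\qquad \|\widehat h\|_4^4\ll X^{5/2+8\delta+o(1)}.
\]

In the first term, insert $u(n)=\int_0^1\widehat u(\theta)e(-n\theta)\dd\theta$ for both copies of $u$, and open the Ramanujan sums. For every $N$, this gives
\[
|(uf)*(u\Lambda_P)(N)|\leq\|\widehat u\|_1^2\sup_\theta\sum_{q\leq P}\frac1{\varphi(q)}\asum_{a(q)}|\widehat f(\theta+a/q)|.
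\]
The large sieve, applied to $f*f$, gives
\[
\sum_{q\leq P}\asum_{a(q)}|\widehat f(\theta+a/q)|^4\ll X\|\widehat f\|_4^4\ll X^{7/2+o(1)}.
\]
By H\"older's inequality, the first term is therefore
\[
\ll X^{\delta/2}\Bigl(\sum_{q\leq P}\varphi(q)^{-1/3}\Bigr)^{3/4}X^{7/8+o(1)}
\ll X^{7/8+\delta/2+o(1)}P^{1/2}\ll X^{1-\delta}.
\]

For the second term, Young's inequality gives $\|\widehat{uf}\|_4\leq\|\widehat u\|_1\|\widehat f\|_4$, and likewise for $h$. By Parseval's identity,
\[
\sum_N|(uf)*(uh)(N)|^2\leq\|\widehat u\|_1^4\|\widehat f\|_4^2\|\widehat h\|_4^2\ll X^{5/2+5\delta+o(1)}.
\]
So this term exceeds $X^{1-\delta}$ in absolute value for only $O(X^{1/2+7\delta+o(1)})$ values of $N$. Since $7\delta<\varepsilon$, we are done.
\end{proof}

\section{The additive problem with digits}\label{sec:digits}

\begin{definition}
A \emph{box of length $l$} is a set
\[
\B=\Bigl\{\sum_{0\leq i<l}d_ig^i:\ d_i\in D_i\Bigr\},
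\]
where each $D_i\subset\{0,\dots,g-1\}$ is a union of at most $2g^\eta$ intervals.
\end{definition}

For a box we have $\widehat\B(x)=\prod_{i<l}\widehat{D_i}(g^ix)$.

\subsection{Fourier estimates for boxes}
The first lemma is a version of the $L^1$ bound in~\cite{may2}, with digit sets that depend on the position.

\begin{lemma}[$L^1$ bound]\label{lem:L1}
If $\B$ is a box of length $l$, then $\|\widehat\B\|_1\leq g^{2\eta l}$. Moreover, for $R\geq1$,
\[
\sum_{r\leq2R}\asum_{a(r)}|\widehat\B(a/r)|\ll(R^2+g^l)g^{2\eta l}.
\]
\end{lemma}

\begin{proof}
We have $|\widehat{D_i}(x)|\leq\min(g,g^\eta/\|x\|)$. The sum of this bound over a coset of $\frac1g\Z/\Z$ is at most an absolute constant times $g^{1+\eta}\log g$. Since $g$ is large,
\[
\sup_x\sum_{0\leq b<g}|\widehat{D_i}(x+b/g)|\leq g^{1+2\eta}.
\]
The factors of $\widehat\B$ with $i\geq1$ have period $1/g$. Averaging over the shifts $b/g$ gives
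\[
\|\widehat\B\|_1\leq g^{2\eta}\int_0^1\prod_{1\leq i<l}|\widehat{D_i}(g^{i-1}x)|\dd x,
\]
and the first claim follows by induction.

The fractions in the second claim are $(2R)^{-2}$-spaced. Gallagher's inequality~\cite[Lemma 1.2]{topics} bounds the sum by $O(R^2\|\widehat\B\|_1+\|\widehat\B'\|_1)$. Bernstein's inequality gives $\|\widehat\B'\|_1\leq2\pi g^l\|\widehat\B\|_1$.
\end{proof}

In our application some of the $D_i$ will be very small. The next lemma therefore assumes only a lower bound for the size of the whole box.

\begin{lemma}[Equidistribution of large boxes]\label{lem:equi}
Let $X=g^{l+1}$, and let $\B$ be a box of length $l$ with $|\B|\geq g^{9l/10}$. Then
\[
\sum_{\substack{1<r\leq X^{1/2}\\ (r,g)=1}}\frac{3^{\omega(r)}}{\varphi(r)}\asum_{a(r)}|\widehat\B(a/r)|
\ll|\B|(\log X)^{-3/20}.
\]
\end{lemma}

\begin{proof}
Call $\log(g/|D_i|)/\log g$ the deficiency of position $i$. By hypothesis, the deficiencies sum to at most $l/10$.

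First let $r\leq(\log X)^{1/3}$. At least $4l/5$ positions have $|D_i|\geq g^{1/2}>2g^\eta$. At such a position $D_i$ contains two consecutive integers, so
\[
|\widehat{D_i}(x)|\leq|D_i|-2+2|\cos\pi x|\leq|D_i|\bigl(1-8\|x\|^2/g\bigr).
\]
Since $r>1$ and $(ag,r)=1$, we have $\|g^ia/r\|\geq1/r$. Hence
\[
|\widehat\B(a/r)|\leq|\B|\exp\bigl(-l/(gr^2)\bigr),
\]
and these $r$ make an acceptable contribution.

Now let $R<r\leq2R$, where $(\log X)^{1/3}\leq R\leq X^{1/2}$. Choose $1\leq j\leq l$ with $g^j\asymp R^2$. There are at least $l/(2j)$ disjoint windows of $j$ consecutive positions, so one of them has total deficiency at most $j/5$. Suppose it starts at $i_0$, and let $\B'$ be the box of length $j$ formed from its digit sets. Then $|\B'|\geq g^{4j/5}$ and
\[
\frac{|\widehat\B(a/r)|}{|\B|}\leq\frac{|\widehat{\B'}(g^{i_0}a/r)|}{|\B'|}.
\]
Multiplication by $g^{i_0}$ permutes the reduced residues modulo $r$. So Lemma~\ref{lem:L1} gives
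\[
\sum_{\substack{R<r\leq2R\\ (r,g)=1}}\asum_{a(r)}|\widehat\B(a/r)|
\ll|\B|\,g^{(1/5+2\eta)j}\ll|\B|R^{1/2}.
\]
Finally use $3^{\omega(r)}/\varphi(r)\ll r^{-19/20}$ and sum over dyadic $R$. This gives $O(|\B|(\log X)^{-3/20})$.
\end{proof}

\subsection{Asymptotics for the model}

\begin{lemma}[Fourier expansion of the model]\label{lem:expand}
Let $1\leq N\leq X$. There are coefficients $\kappa(a/r)$ such that, whenever $(n(N-n),g)=1$,
\[
\Lambda_Q(n)\Lambda_Q(N-n)=\mathfrak S_g(N)
+\sum_{\substack{r\leq X^{1/2},\ r\nmid g\\ r\ \mathrm{squarefree}}}\asum_{a(r)}\kappa(a/r)e(an/r)+O(X^{-1/5}).
\]
They satisfy
\[
\kappa(a/r)\ll\frac{3^{\omega(r)}}{\varphi(r)}\log\log X.
\]
\end{lemma}

\begin{proof}
Put $F_p(n)=-c_p(n)/(p-1)$. The left-hand side is the sum, over squarefree $q_1,q_2\leq Q$, of
\[
\prod_{p\mid q_1}F_p(n)\prod_{p\mid q_2}F_p(N-n).
\]
Each $p\mid q_1q_2$ contributes one of the three functions $F_p(n)$, $F_p(N-n)$ and $F_p(n)F_p(N-n)$. Their means modulo $p$ are $0$, $0$ and $c_p(N)/(p-1)^2$. Their other Fourier coefficients have modulus at most $1/(p-1)$.

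By the Chinese remainder theorem, every frequency has a squarefree denominator $r\leq Q^2$. The total coefficient of the frequency $a/r$ has modulus at most
\[
\frac{3^{\omega(r)}}{\varphi(r)}\prod_{p\nmid r}\Bigl(1+\frac{|c_p(N)|}{(p-1)^2}\Bigr)
\ll\frac{3^{\omega(r)}}{\varphi(r)}\log\log X.
\]

The frequencies with $r\mid g$ are obtained by replacing the local function at each $p\nmid g$ by its mean. Their total is
\[
\sum_{e_1,e_2\mid g}\frac{\mu(e_1)\mu(e_2)c_{e_1}(n)c_{e_2}(N-n)}{\varphi(e_1)\varphi(e_2)}
\sum_{\substack{d\leq Q/\max(e_1,e_2)\\ (d,g)=1}}\frac{\mu(d)^2c_d(N)}{\varphi(d)^2}.
\]
Since $|c_d(N)|\leq(d,N)$, completing the inner sum costs $O(X^{o(1)}/Q)$. For $(n,g)=1$ we have $\sum_{e\mid g}\mu(e)c_e(n)/\varphi(e)=g/\varphi(g)$. So the completed expression is $\mathfrak S_g(N)$.
\end{proof}

\begin{proposition}[The model problem]\label{prop:model}
Let $\A$ be digital and let $X=g^k$. Let $u$ be the indicator of $\{n\in\A:n\leq X,\ (n,g)=1\}$. For every $X/g\leq N<X$,
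\[
(u\Lambda_Q)*(u\Lambda_Q)(N)=\Bigl(\mathfrak S_g(N)+O\bigl((\log X)^{-1/7}\bigr)\Bigr)r_\A(N)+O(X^{1-\delta}).
\]
\end{proposition}

\begin{proof}
Sort the pairs $(n,n')$ counted by $r_\A(N)$ according to the numbers of digits $l,l'$ of $n,n'$, the last digit $d_0$ of $n$, and the carries in the addition. There are at most $gk^22^k\ll X^{\delta/2}$ classes.

Within a class, the $i$th digits of $n$ and $n'$ have a fixed sum $s_i$. Put $D_{l,i}=\{0\}$ for $i\geq l$. Then, for $1\leq i<k$, the $i$th digit of $n$ ranges independently over
\[
D_{l,i}\cap(s_i-D_{l',i}).
\]
This is a union of at most $2g^\eta$ intervals. So $n$ ranges over a set $d_0+g\B$, where $\B$ is a box of length $k-1$. The sizes of these boxes add up to $r_\A(N)$.

The classes with $|\B|<X^{1-2\delta}$ contribute $O(X^{1-3\delta/2+o(1)})$, both to the convolution and to $\mathfrak S_g(N)r_\A(N)$.

For every other class we have $|\B|\geq g^{9(k-1)/10}$. Sum Lemma~\ref{lem:expand} over $n\in d_0+g\B$. The frequency $a/r$ contributes at most $|\kappa(a/r)||\widehat\B(ga/r)|$. Since $r$ is squarefree and $r\nmid g$, the reduced denominator of $ga/r$ exceeds $1$ and is coprime to $g$. The map $a/r\mapsto ga/r$ is at most $g$-to-one. Lemma~\ref{lem:equi} therefore gives
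\[
\sum_{n\in d_0+g\B}\Lambda_Q(n)\Lambda_Q(N-n)
=|\B|\Bigl(\mathfrak S_g(N)+O\bigl((\log X)^{-3/20}\log\log X\bigr)\Bigr).
\]
As $3/20>1/7$, summing over the classes completes the proof.
\end{proof}

\section{Proof of Theorems~\ref{MT1} and~\ref{MT2}}\label{sec:final}

\subsection{The asymptotic formula}
\begin{proof}[Proof of Theorem~\ref{thm:asymp}]
By summing over $k$, it suffices to treat $X/g\leq N<X$ with $X=g^k$. Let $u$ be as in Proposition~\ref{prop:model}. Its support is a disjoint union of at most $gk$ sets $d_0+g\B$, where $\B$ is a box of length less than $k$. By Lemma~\ref{lem:L1},
\[
\|\widehat u\|_1\leq gkX^{2\eta}\ll X^{\delta/4}.
\]
Propositions~\ref{prop:replace} and~\ref{prop:model} now give the required formula for $(u\Lambda)*(u\Lambda)(N)$, with $O(X^{1/2+\varepsilon})$ exceptions. Proper prime powers and primes dividing $g$ change the sum by $O(X^{1/2+o(1)})$.
\end{proof}

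Since $\mathfrak S_g(N)\gg1$ for even $N$, it remains to show that
\begin{equation}\label{eq:goal}
r_\A(N)\gg N^{1-\delta/2}
\end{equation}
for the relevant sets $\A$ and even numbers $N$.

\subsection{Counting digital representations}

\begin{lemma}[Lower bound for $r_\A$]\label{lem:lower}
Let $D\subset\{0,\dots,g-1\}$ and $D'\subset\{1,\dots,g-1\}$ be unions of at most $g^\eta$ intervals, with $|D|\geq0.51g$ and $D\setminus\{0\}\subset D'$. Let $\A$ be the digital set of integers whose leading digit lies in $D'$ and whose other digits lie in $D$. Put $\A_0=\A\cup\{0\}$.

Let $N$ be even, let $j\geq1$, and put $m=\lfloor N/g^j\rfloor$. If $m$ and $m-1$ both lie in $\A_0+\A_0$, then
\[
r_\A(N)\geq(g/50)^{j-1}\gg g^{(1-\delta/4)j}.
\]
\end{lemma}

\begin{proof}
For any integer $t$, there are at least $2|D|-g\geq g/50$ digits $d\in D$ such that $t-d$ is congruent modulo $g$ to an element of $D$. They form a union of at most $3g^\eta$ intervals.

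Take $t=N$. Since $N$ is even, for each $p\mid g$ at least a third of the residues $d$ modulo $p$ satisfy $p\nmid d(N-d)$. By inclusion--exclusion, the number of our digits with $(d(N-d),g)=1$ is at least
\[
\frac{g}{50}\,3^{-\omega(g)}-3g^\eta\,3^{\omega(g)}.
\]
This is positive for large $g$. So we can choose the last digits of $n$ and $n'$ in $D$, coprime to $g$, with sum congruent to $N$.

Choose the digits in positions $1,\dots,j-1$ in turn. Whatever the incoming carry, there are at least $g/50$ choices that produce the correct digit of $N$. If the final carry is $c\in\{0,1\}$, write $m-c=v+v'$ with $v,v'\in\A_0$, and add $vg^j$ and $v'g^j$ to the two numbers. Both results lie in $\A$. When $v$ or $v'$ is zero, this uses $D\setminus\{0\}\subset D'$.
\end{proof}

Taking $g^j\leq N<g^{j+1}$, we see that~\eqref{eq:goal} holds for all even $N\geq g$ provided that
\begin{equation}\label{eq:basis}
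\{0,1,\dots,g-1\}\subset\A_0+\A_0.
\end{equation}

\subsection{A missing digit}
\begin{proof}[Proof of Theorem~\ref{MT1}]
Take $D=\{0,\dots,g-1\}\setminus\{a_0\}$ and $D'=D\setminus\{0\}$.

\textbf{The case $a_0\neq1$.}
Here~\eqref{eq:basis} holds. The only number to check is $a_0$ itself when $a_0\geq2$, and $a_0=(a_0-1)+1$. The result follows from Theorem~\ref{thm:asymp}.

\textbf{The case $a_0=1$.}
We apply Theorem~\ref{thm:asymp} with $\varepsilon=1/4$, so that $\delta=1/32$. Let $\mathcal E$ be the set of integers $m\geq-1$ outside $\A_0+\A_0$. For $m\geq0$, write $m=gm'+m_0$ with $0\leq m_0<g$.

If $m_0\neq1$, then $m_0$ is a sum of two elements of $D$. If $m_0\neq g-1$, then so is $g+m_0$. Hence every non-negative $m\in\mathcal E$ satisfies
\[
(m_0=1\ \text{ or }\ m'\in\mathcal E)
\qquad\text{and}\qquad
(m_0=g-1\ \text{ or }\ m'-1\in\mathcal E).
\]
By induction, every element of $\mathcal E$ is congruent to $\pm1$ modulo $g$. Indeed, a least counterexample would produce two smaller consecutive elements of $\mathcal E$, which is impossible. It follows that each non-negative element has the form $g(x+1)\pm1$ for a smaller $x\in\mathcal E$. So $\mathcal E$ has $O(2^t)$ elements below $g^t$.

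Now let $g^{k-1}\leq N<g^k=X$, and put $t=\lfloor\delta k/4\rfloor$ and $j=k-t$. The hypothesis of Lemma~\ref{lem:lower} fails for
\[
\ll2^tg^{k-t}\ll X^{1-\delta/8}=X^{1-1/256}
\]
even values of $N$. For the others, the lemma gives $r_\A(N)\gg X^{(1-\delta/4)^2}$, which implies~\eqref{eq:goal}. Summing over $k$ completes the proof.
\end{proof}

\subsection{Small digits and missing words}
\begin{proof}[Proof of Theorem~\ref{MT2}]
For part (1), take $D=\{0,\dots,\lfloor0.51g\rfloor\}$ and $D'=D\setminus\{0\}$. Then~\eqref{eq:basis} holds, and Theorem~\ref{thm:asymp} gives the result.

For part (2), choose $m$ large in terms of $\varepsilon$ and put $g=b^m$. After passing to a subword, we may assume that $w$ has length $3m$. Read each of its subwords of length $m$ as a digit in base $g$. Let $D$ be the complement of these at most $2m+1$ digits, and let $D'=\{1,\dots,g-1\}$. For large $m$, the hypotheses of Lemma~\ref{lem:lower} on $D$ and $D'$ hold, and so does~\eqref{eq:basis}.

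An occurrence of $w$ in a base $b$ expansion covers two complete consecutive base $g$ digits. The lower of the two is not the leading digit, and it does not lie in $D$. Hence no element of $\A$ contains $w$, and Theorem~\ref{thm:asymp} again gives the result.
\end{proof}

\begin{thebibliography}{99}

\bibitem{dm} C. Dartyge and C. Mauduit, \emph{Nombres presque premiers dont l'\'ecriture en base $r$ ne comporte pas certains chiffres}, J. Number Theory \textbf{81} (2000), 270--291.

\bibitem{ems} P. Erd\H{o}s, C. Mauduit and A. S\'ark\"ozy, \emph{On arithmetic properties of integers with missing digits I: Distribution in residue classes}, J. Number Theory \textbf{70} (1998), 99--120.

\bibitem{green} B. Green, \emph{On S\'ark\"ozy's theorem for shifted primes}, J. Amer. Math. Soc. \textbf{37} (2024), 1121--1201.

\bibitem{gt} L. Grimmelt and J. Ter\"av\"ainen, \emph{The exceptional set in Goldbach's problem with two Chen primes}, arXiv preprint, 2025.

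\bibitem{hb} D. R. Heath-Brown, \emph{The ternary Goldbach problem}, Rev. Mat. Iberoamericana \textbf{1} (1985), 45--59.

\bibitem{huxley} M. N. Huxley, \emph{Large values of Dirichlet polynomials III}, Acta Arith. \textbf{26} (1975), 435--444.

\bibitem{ik} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, American Mathematical Society, 2004.

\bibitem{jutila} M. Jutila, \emph{On Linnik's constant}, Math. Scand. \textbf{41} (1977), 45--62.

\bibitem{ls} J. Leng and M. Sawhney, \emph{Vinogradov's theorem for primes with restricted digits}, Int. Math. Res. Not. IMRN (2025).

\bibitem{ll} H. Li and Z. Liu, \emph{Fourth moments of prime exponential sums and exceptional sets for sums and differences of primes}, arXiv:2610.26756.

\bibitem{may1} J. Maynard, \emph{Primes with restricted digits}, Invent. Math. \textbf{217} (2019), 127--218.

\bibitem{may2} J. Maynard, \emph{Primes and polynomials with restricted digits}, Int. Math. Res. Not. IMRN (2022), 10626--10648.

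\bibitem{topics} H. L. Montgomery, \emph{Topics in Multiplicative Number Theory}, Lecture Notes in Math. 227, Springer, 1971.

\bibitem{mv} H. L. Montgomery and R. C. Vaughan, \emph{The exceptional set in Goldbach's problem}, Acta Arith. \textbf{27} (1975), 353--370.

\bibitem{mvbook} H. L. Montgomery and R. C. Vaughan, \emph{Multiplicative Number Theory I: Classical Theory}, Cambridge University Press, 2007.

\bibitem{qrh} OpenAI, \emph{The quasi-Riemann hypothesis: a zero-free half-plane $\Re s>7/8$}, preprint, 30 September 2026, \url{https://github.com/openai/math}.

\bibitem{pintz} J. Pintz, \emph{A new explicit formula in the additive theory of primes with applications II. The exceptional set in Goldbach's problem}, arXiv:1804.09084.

\bibitem{pa} J. Pintz and I. Alth\"ofer, \emph{The Goldbach exceptional set: an exponent $7/12$ and conditional refinement}, arXiv:2610.15559.

\end{thebibliography}

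\end{document}
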